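\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\qu}{\mathbf{Q}}
\newcommand{\zet}{\mathbf{Z}}
\newcommand{\ce}{\mathbf{C}}
\newcommand{\pe}{\mathbf{P}}
\newcommand{\ex}{\mathbf{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\tp}{\tilde{p}}
\begin{document}
\title{On the distribution of alternating Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\epsilon>0$ and let $n$ be large in terms of $\epsilon$. We show that
$O_n(H^{(1/4+\epsilon)n})$ monic integer polynomials of degree $n$ and height
at most $H$ have Galois group $A_n$. The constant $1/4$ is best possible.
\end{abstract}
\maketitle

\section{Introduction}
An integer polynomial whose Galois group is not the symmetric group is an
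exception, and one would like to know how often each kind of exception occurs.
For a subgroup $G$ of $S_n$ put
\begin{eqnarray*}
 N_n(H;G) &=& \#\{(a_1,\ldots,a_n)\in\zet^n : |a_i|\le H \; (1\le i\le n)
 \mbox{ and}\\
 && X^n+a_1X^{n-1}+\ldots+a_n \mbox{ has Galois group } G\}.
\end{eqnarray*}
After work of van der Waerden (\cite{W}) and Gallagher (\cite{G}), Dietmann
(\cite{D}) proved that
\[
 N_n(H;G)\ll_{n,\epsilon} H^{n-1+1/|S_n/G|+\epsilon}.
\]
Among proper subgroups this is weakest for $G=A_n$, which has remained the
hardest case (see \cite{CD}). Bhargava (\cite{B}) obtained $O_n(H^{n-1})$ for
all $G\ne S_n$. Power savings over $H^{n-1}$ for transitive $G$ were then found
by Anderson, Chow, Dietmann, Hokken, Koymans, Lemke Oliver, Sawin and
Shusterman, and by Entin; we refer to the account in \cite{BP}. Most recently,
Ben-Porath (\cite{BP}) used the uniform Bombieri--Lang theorem of Alp\"oge et
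al.\ to show that
\[
 N_n(H;A_n)\ll_n H^{\lceil n/2\rceil+1} \qquad (n\ge 6),
\]
and he reports a formal proof of the exponent $\lceil n/2\rceil+\epsilon$ for
$n\ge 8$. In the other direction, Bary-Soroker, Ben-Porath and Matei
(\cite{BBM}, Theorem 1.2) proved that
\begin{equation}\label{lower}
 N_n(H;A_n)\gg_n H^{n/4} \qquad (n\ge 4).
\end{equation}
We show that for large $n$ the lower bound is essentially the truth.

\begin{theorem}\label{main}
For every $\epsilon>0$ there is an $n_0$ such that for all $n\ge n_0$ we have
\[
 N_n(H;A_n)\ll_n H^{(1/4+\epsilon)n}.
\]
\end{theorem}

The exponent for $A_n$ is therefore $n/4+o(n)$. Conjecture 1.5 of \cite{BP}
predicts $n/4+O(1)$. Theorem \ref{main} gives the main term of this conjecture,
but we do not obtain the bounded error term, and we have not computed $n_0$.
Like the bounds in \cite{BP}, Theorem \ref{main} rests on the uniform
Bombieri--Lang theorem, which enters only through Lemma \ref{slice}.

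Let $E_n(H)$ count the irreducible polynomials as above whose group is not
$S_n$, and let $I_n(H)$ count those among them whose group is imprimitive.

\begin{corollary}\label{cor}
Let $\epsilon>0$ and let $n$ be large in terms of $\epsilon$. If $\gcd(n,6)=1$,
then
\[
 H^{n/4}\ll_n E_n(H)\ll_n H^{(1/4+\epsilon)n}.
\]
If $\gcd(n,6)>1$, then $E_n(H)=I_n(H)\,(1+O_n(H^{-n/13}))$.
\end{corollary}

Indeed, the primitive groups other than $A_n$ and $S_n$ contribute $O_n(H^7)$
by Theorem 1.3 of \cite{BP}. Groups with $r$ blocks of size $m$ contribute
$O_{n,\epsilon}(H^{m+r-1+\epsilon})$ by Theorem 1.6 of \cite{BBM}. If
$p\in\{2,3\}$ divides $n$, then polynomials in $X^p$ show that
$I_n(H)\gg_n H^{n/p}$. Together with the order of magnitude of $I_n(H)$
announced in Theorem 1.4 of \cite{BP}, the corollary gives for instance
$E_n(H)\asymp_n H^{n/3}(\log H)^2$ for all large odd multiples $n$ of $3$.

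Theorem \ref{main} comes from its analogue over function fields. Let $T$ be a
smooth projective complex curve. Identify $\pe^n$ with the space of binary
forms of degree $n$, so that a morphism $T\to\pe^n$ is a binary form over
$\ce(T)$, up to scalars.

\begin{theorem}\label{geo}
For every $\epsilon>0$ there is an $n_0$ with the following property. Let
$n\ge n_0$, and let $d$ be large in terms of $n$ and $T$. Let $\cM$ be an
irreducible variety of morphisms $T\to\pe^n$ of degree $d$ whose very general
member has Galois group $A_n$. Then
\[
 \dim\cM\le(1/4+\epsilon)nd.
\]
\end{theorem}

The reduction of the counting problem to the canonical classes of subvarieties
is taken from \cite{BP}. We pass from there to curves by Mori's Frobenius
argument (\cite{M}; compare \cite{JLR}). The main work lies in Theorem
\ref{geo}. Even monodromy ties together the poles of a first order deformation
of a root, either at a triple root or at a pair of double roots. We filter the
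tangent space of $\cM$, using many auxiliary variables, so that these ties
become vanishing conditions. In the spirit of Castelnuovo and Halphen, the
pairs of double roots either lie on a curve or surface of small degree, which
gives further conditions, or they can be separated by polynomials of small
degree. In the latter case a Lindeberg type replacement turns the vanishing
conditions into random ones.

\section{Preparations}
We write $K_Y$ for a canonical class and $a_+=\max\{a,0\}$. For a divisor $E$
on a curve, $L(E)$ is its Riemann--Roch space and $\chi(E)=h^0(E)-h^1(E)$.

\begin{lemma}\label{slice}
Let $Y$ be a geometrically irreducible variety over $\qu$ with a finite
morphism $\varphi:Y\to\mathbf{A}^n$. Take a smooth projective model on which
$\varphi$ extends to a morphism to $\pe^n$, with canonical class $K$, and let
$L$ be the pull-back of a hyperplane. Suppose that $K+bL$ is big for a positive
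integer $b$. Then outside a proper closed subset of $Y$ there are $O_Y(H^b)$
rational points with image in $(\zet\cap[-H,H])^n$.
\end{lemma}
\begin{proof}
For $b\ge\dim Y$ this is the trivial bound. Otherwise, by Bertini's theorem and
adjunction, $b$ general integral linear forms give a map $Y\to\mathbf{A}^b$
whose geometric generic fibre is irreducible and of general type. Now apply
Proposition 3.6 of \cite{BP}.
\end{proof}

\begin{lemma}\label{curves}
Let $n\ge5$, let $Y$ be a smooth complex projective variety, and let
$\varphi:Y\to\pe^n$ be generically finite onto its image. Suppose that the
corresponding form over $\ce(Y)$ is separable, with Galois group $A_n$ or $1$.
Let $L$ be the pull-back of a hyperplane, and let $a$ be a positive integer
such that $K_Y+aL$ is not pseudo-effective. Then there is a curve $T$ and, for
arbitrarily large $d$, an irreducible variety of morphisms $T\to\pe^n$ of
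degree $d$ which has dimension at least $ad-O(1)$ and whose very general member
has Galois group $A_n$ or $1$.
\end{lemma}
\begin{proof}
Apply Corollary 1.3.3 of \cite{BCHM} to a klt boundary $\qu$-linearly
equivalent to $aL$. We obtain a birational contraction of $Y$ to a
$\qu$-factorial klt variety $F$, and a Mori fibre space $F\to S$ on whose
fibres $-(K_F+aL_F)$ is ample; here $L_F$ is the push-forward of $L$. If
$\dim S>0$, replace $Y$ by a resolution of a very general fibre. The Galois
group is then replaced by a normal subgroup, so the hypotheses persist. By
induction we may assume that $F$ is a Fano variety of Picard number one.

The tangent sheaf of such a variety is ample on a general complete intersection
curve $T$ of large degree (\cite{LL}, \S3; see also \cite{O}). This curve lies
in the smooth locus $F^\circ$, and by Bertini's theorem restriction to $T$ does
not change the Galois group. Spread everything out over a finitely generated
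ring, and reduce to a finite field $\mathbf{F}_q$ over which these geometric
properties persist. Compose $T\to F^\circ$ with the $q^i$-th power Frobenius of
$T$. This leaves the Galois group unchanged. An ample bundle on a curve is
$p$-ample (\cite{H1}, \S7), so for large $i$ the pull-back of the tangent
bundle has no $H^1$. Hence the scheme of morphisms $T\to F^\circ$ is smooth
over the base ring at this point, of relative dimension
\[
 -q^iK_F\cdot T-O(1)\ge aq^iL_F\cdot T-O(1).
\]
We thus obtain a family of this dimension over $\ce$. A Galois group can only
shrink under specialisation, so its very general member has the same group as
$F$. Composition with $\varphi$ is generically finite on the family and yields
morphisms of degree $d\le q^iL_F\cdot T$. As the dimension tends to infinity
with $i$, so does $d$.
\end{proof}

The next lemma is a version of Max Noether's bound for plane curves (see
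\cite{H2}).

\begin{lemma}\label{noether}
Let $\Delta$ be the polar divisor of a function of degree $b\ge1$ on a smooth
projective curve. Suppose that $h^1(r\Delta)\le c$ for an integer $r\ge0$, and
put $W=(r+1)b$. Then every divisor $E$ satisfies
\[
 h^0(E)\le\frac{(W+\chi(E)+c)_+^2}{4W}.
\]
\end{lemma}
\begin{proof}
By the base point free pencil trick, $h(i)=h^0(E+i\Delta)$ is convex. Suppose
that $h(0)>0$, put $s=h(0)-h(-1)$, and let $a\ge1$ be least with $h(-a)=0$.
Then $h^0(E)\le as$. Since $h(1-a)>0$, we have $h^1(E+(r+1-a)\Delta)\le c$, so
convexity gives $h^1(E)\le(r+1-a)_+(b-s)+c$. By the Cauchy--Schwarz inequality,
$h^1(E)\le(\sqrt W-\sqrt{h^0(E)})^2+c$. Therefore
$\chi(E)\ge2\sqrt{Wh^0(E)}-W-c$.
\end{proof}

\begin{lemma}\label{random}
Fix a curve $T$, a point $o\in T$ and a number $\nu$. Let $\pi:C\to T$ have
degree at most $\nu$, and let $\cG$ be a set of at most $\nu d$ points of $C$,
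none above $o$. Let $M$ be an effective divisor disjoint from $\cG$ such that,
for each $p\in\cG$, some element of $L(M)$ is non-zero at $p$ and zero at the
other points of $\cG$ in the same fibre. Let $Z\subset\cG$ contain each point
independently with probability $\lambda$. Then, as $d\to\infty$, uniformly for
$\deg E\le\nu d$ we have
\[
 \ex\,h^0(E-Z)\le\max_{S\subset\cG}\bigl(h^0(E-S)-\lambda|\cG\setminus S|\bigr)
 +\deg M+o(d).
\]
\end{lemma}
\begin{proof}
For $p\in\cG$ let $j_p$ be the least $j\ge0$ such that some section of
$E+j\pi^*o$ is non-zero at $p$ and zero at all points of $Z$ outside the fibre
of $p$. Multiplying by functions on $T$, we see that altering $Z$ in one fibre
changes $j_p$ by $O_T(1)$. By the bounded differences inequality (\cite{McD}),
with probability $1-o(1)$ we have $|j_p-\ex j_p|\le d^{2/3}$ for all $p$.

Choose an integer $j\in[0,d^{5/6}]$ such that only $o(d)$ points satisfy
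$|\ex j_p-j|\le2d^{2/3}$. Let $S$ and $S'$ consist of the remaining points with
$\ex j_p>j$ and with $\ex j_p<j$, respectively. In the above event, a section
of $E+j\pi^*o$ which vanishes on $Z$ outside one fibre also vanishes on $S$.
Hence evaluation of the sections of $E+j\pi^*o+M-S$ on $Z\cap S'$ is
surjective, and its kernel contains $L(E-Z)$. So
\[
 h^0(E-Z)\le h^0(E-S)+j\nu+\deg M-|Z\cap S'|.
\]
It remains to take expectations.
\end{proof}

From now on let $k=\ce(T)$, and let $\Omega$ be an algebraic closure of $k(X)$.
The \textit{height} of a polynomial over $k$ is the degree of the map from $T$
to projective space given by its coefficients; it is additive on products. A
\textit{correspondence} is a squarefree polynomial over $k$ in two variables,
each irreducible factor of which involves both. Let $Q(X,Z)$ be a
correspondence of degree $q\ge1$ in $Z$. For $\sigma\in\Omega$ transcendental
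over $k$, let $\Lambda(\sigma)$ be the set of the $q$ roots of $Q(\sigma,Z)$,
which we call the \textit{labels} of $\sigma$. Give each label an independent
exponential clock of rate one, and let $\theta(\sigma)$ be the first time at
which a label of $\sigma$ rings.

\begin{lemma}\label{labels}
Let $F(X,X')$ be a correspondence which is proportional to $F(X',X)$ and prime
to $X-X'$. Give its roots $X'=\sigma\in\Omega$ weights $m_\sigma\ge0$ with sum
$1$. Suppose that roots of the same irreducible factor have equal weight, and
that each factor has the same total weight as its transpose. Then there is a
correspondence $Q$, of degree $O(1)$ and height $O(\mathrm{height}\,F)$, such
that
\[
 \omega=\sum_{\theta(\sigma)>\theta(X)}m_\sigma
 -\sum_{\theta(\sigma)<\theta(X)}m_\sigma
\]
satisfies $\ex\,\omega_+^2\le1/4$. The implied constants depend only on
$\deg F$.
\end{lemma}
\begin{proof}
In each case below, the bounds for the degree and height follow by elimination.
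If all $m_\sigma\le1/4$, take $Q=Z-X$. As $\ex\,\omega_+^2$ is convex in the
weights, it is largest when four of them equal $1/4$. The number of negative
terms in $\omega$ is then uniform on $\{0,\ldots,4\}$, so
$\ex\,\omega_+^2=\frac15(1+\frac14)=\frac14$.

Now let the largest weight be $m>1/4$, attained on a factor $F_1$ of degree
$l\le3$ in $X'$. Let $R$ be the first sum in the definition of $\omega$, so
that $\omega_+\le R$. Suppose first that $F_1$ is symmetric and $l=1$. Then
$F_1$ is the graph of an involution, and we let the only label of $X$ be a
generator of its fixed field. The root of $F_1$ has the same label. The other
roots fall into classes of weights $w_i\le2m$ with independent clocks. Thus
\[
 \ex R^2=\tfrac13(1-m)^2+\tfrac16\sum w_i^2\le\tfrac13(1-m)<\tfrac14 .
\]

In the remaining cases we arrange that each label of $X$ is shared by roots of
total weight at least $m$, and that $\ex R\le1/3$. Then $R\le3/4$, whence
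$\ex R^2\le1/4$. Note that a root sharing a proportion $\beta$ of the labels of
$X$ is counted in $R$ with probability $(1-\beta)/(2-\beta)\le1/2$.

If $F_1$ is not symmetric, then $2lm\le1$. So $l=1$, and $F_1$ is the graph of
a rational map $\phi$. Take $\Lambda(X)=\{X,\phi(X),\ldots,\phi^4(X)\}$. Each
label is shared by $\phi(X)$ or by all preimages of $X$. These roots have total
weight $2m>1/2$ and $\beta\ge4/5$, so
$\ex R\le\frac12\cdot\frac16+\frac12\cdot\frac12=\frac13$.

Finally let $F_1$ be symmetric with $l\in\{2,3\}$. It defines an $l$-regular
graph on the transcendental elements of $\Omega$, and $\mathrm{Aut}(\Omega/k)$
is transitive on its oriented edges. Consider the connected sets $A$ of $13$
vertices, or the components if these are smaller. Let $\Lambda(X)$ consist of
the elements $\prod_{a\in A}(c-a)$ with $X\in A$. For general $c\in\ce$ the
finitely many sets $A$ in question give distinct transcendental labels. If the
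sets are components, the roots of $F_1$ have $\beta=1$. Otherwise, observe that
$[k(A):k(a)]$ is the same for adjacent $a\in A$, and hence for all $a\in A$. So
in a random conjugate of $A$ containing $X$, the vertex $X$ is equally likely
to occupy each position. Since $A$ spans at least $12$ edges, the roots of
$F_1$ have $\beta\ge24/(13l)$. For $l=2$ we conclude as before. For $l=3$ we
get $\ex R\le\frac34\cdot\frac5{18}+\frac14\cdot\frac12=\frac13$.
\end{proof}

\section{Proof of Theorem \ref{main}}
We assume Theorem \ref{geo}, with $\epsilon/2$ in place of $\epsilon$, and put
$a=\lfloor(1/4+\epsilon/2)n\rfloor+1$. Each monic integer polynomial $f$ with
group $A_n$ gives a rational point on the variety $y^2=\mathrm{disc}(f)$, which
is finite over $\mathbf{A}^n$. We show that any set of such points has
$O(H^{a+1})$ members of height at most $H$, by induction on the dimension of
its Zariski closure $Y$. This suffices when $n$ is large.

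We may assume that $Y$ is irreducible and of positive dimension. Its rational
points are dense, so it is geometrically irreducible. Specialising at a smooth
point of our set shows that the generic polynomial has group $A_n$ over
$\qu(Y)$. Its group over $\ce(Y)$ is a normal subgroup, hence $A_n$ or $1$.

Suppose that $K+aL$ is not pseudo-effective on a smooth projective model of
$Y$. Then Lemma \ref{curves} provides families of dimension at least $ad-O(1)$
with $d$ arbitrarily large. If their group is $A_n$, this contradicts Theorem
\ref{geo}. If it is trivial, each member is given by $n$ maps $T\to\pe^1$ whose
degrees add up to $d$. Then the dimension is at most $2d+n$, which is again a
contradiction.

Hence $K+aL$ is pseudo-effective, and $K+(a+1)L$ is big. Lemma \ref{slice}
bounds the points outside a proper closed subset of $Y$, and the induction
hypothesis bounds the rest. This proves Theorem \ref{main}.

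\section{Proof of Theorem \ref{geo}}
Put $N=nd$, let $g$ be the genus of $T$, and fix a small $\delta>0$. We shall
show that $\dim\cM\le N/4+O(\delta N)$.

We use further parameters $B,J,\rho,\eta,B'$. Each of $J,1/\rho,1/\eta,B'$ is
large in terms of $\delta$ and the preceding parameters. Thus $B'$ is a
function of $B$ and $\delta$. The number $B$ will be chosen in Step 2 from a
finite list depending only on $\delta$. Finally $n$ is large in terms of
$\delta$, and $d$ is large in terms of $n$ and $T$. Constants implied by $O$
are absolute, and those implied by $O_B$ may depend on $B$ and $\delta$.

\subsection*{Step 1. The tangent space}
For $f\in\cM$ let $x$ be a root, let $C$ be the smooth projective curve with
function field $k(x)$, and let $\pi:C\to T$ be the projection. The maps $\pi$
and $x$ have degrees $n$ and $d$. Write $e_p$ and $e'_p$ for their ramification
indices at $p$. Ramification points and branch points always refer to $\pi$.
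The degree of the discriminant shows that $\sum(e_p-1)\le2N$.

We replace $\cM$ by a small analytic ball around a general point, and do so
again whenever convenient. In this way any finite number of ranks, orders of
vanishing, coincidences and constructible conditions may be assumed constant on
$\cM$. In particular the curves $C$ form a smooth family, in which the branch
points and ramification points move holomorphically, with constant $e_p$ and
$e'_p$. After a constant M\"obius transformation, $x$ is finite at all
ramification points. Fix a point $o\in T$ which is not a branch point.

A tangent vector $\partial$ of $\cM$ gives an element $u=\partial x$ of $k(x)$,
the derivative being taken with the point of $T$ fixed. Since
$u=-(\partial f)(x)/f'(x)$, this identifies the tangent space with a subspace
$U\subset k(x)$. Away from the ramification points, the poles of $u$ are
bounded by $2(x)_\infty$. Near a ramification point write $t=t_0+s^{e_p}$,
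where $t$ and $s$ are local coordinates on $T$ and $C$. Then
\[
 u=\partial x|_s-\tau\,\frac{dx}{dt},\qquad\tau=\partial t_0 .
\]
So $u$ has a pole of order at most $(e_p-e'_p)_+$, and none if $\tau=0$. The
functional $\tau$ depends only on the branch point.

To \textit{discard} a branch point is to replace $U$ by the kernel of $\tau$;
the points above it are then ignored. We shall discard $O(\delta N)$ branch
points, and pass to submanifolds of $\cM$ of codimension $O(\delta N)$. It
therefore suffices to bound the dimension of the final space $U$. To begin
with, we discard the at most $2\delta N$ branch points having more than
$1/\delta$ ramification points above them.

Call $p$ a \textit{fold} if $e_p=2e'_p$, and a \textit{free} fold if moreover
no other fold has the same values of $x$ and $\pi$. In each fibre we divide the
free folds into \textit{pairs} $\{p,p'\}$, leaving over at most one. There are
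at most $N$ pairs.

Let $\cS(a,c)$ be the space of polynomials in two variables, of degree at most
$a$ in each, with coefficients in $L(\lfloor c\rfloor o)$. We regard them as
functions on $\ce^2\times(T\setminus\{o\})$. The elements of $\cS(B,Bd/n)$ are
said to have \textit{size} at most $B$. A polynomial of height $h$ can be
scaled so that its coefficients lie in $L((h+g)o)$. Hence factors, products,
resultants and discriminants of polynomials of size $O_B(1)$ may be taken to
have size $O_B(1)$. If $P\in k[X]$ is non-zero and of size $O_B(1)$, then
$P(x)\ne0$, and $P(x)$ has $O_B(d)$ zeros on $C$.

We use the following remark twice. Suppose that some points, depending
holomorphically on $f\in\cM$, impose a constant number $h$ of conditions on
$\cS=\cS(a,c)$. If $F\in\cS$ vanishes at these points for $f=f_0$, then it does
so along an analytic subset through $f_0$ of codimension at most $h$. Indeed,
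the pairs $(f,F)$ with this vanishing property form a manifold of dimension
$\dim\cM+\dim\cS-h$, and the subset is a fibre of its map to $\cS$. To
\textit{fix} $F$ is to replace $\cM$ by a ball in the smooth locus of this
subset, close to $f_0$.

\subsection*{Step 2. Special pairs}
Say that a pair lies on $F$ if $F$ vanishes at $(x(p),x(p'),\pi(p))$ for one of
its two orderings. Let $b(B)$ be the largest number of pairs lying on one
non-zero polynomial of size at most $B$. Starting from $B=1$ and iterating
$B\mapsto B'$ at most $\delta^{-2}+1$ times, we find $B$ with
$b(B')-b(B)\le\delta^2N$. Fix a polynomial $F$ attaining $b(B)$, at a cost of
$O_B(d)$ dimensions. The pairs lying on it are \textit{special}, and the others
are \textit{ordinary}. Multiplying by $F$, we see that
\begin{equation}\label{few}
\begin{array}{c}
 \mbox{at most $\delta^2N$ ordinary pairs lie on any}\\
 \mbox{non-zero polynomial of size at most $B'-B$.}
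\end{array}
\end{equation}

Now replace $F$ by the product of the distinct irreducible factors of
$F(X,X')F(X',X)$ which involve both variables and differ from $X-X'$. After
discarding $O_B(d)$ branch points, all special pairs still lie on $F$. Let
$\sigma$ run over the roots of $F$ in $\Omega$, and let $\cK_1$ be the field
they generate over $k(X)$. We distinguish two cases.

In the \textit{inert case}, the prime $f$ of $k[X]$ is inert in $\cK_1$. Give
each factor of $F$ a total weight proportional to the number of ordered special
pairs at which it vanishes, share this equally among its roots, and take $Q$
from Lemma \ref{labels}. In the \textit{split case}, when $f$ is not inert,
take $Q=Z-X$. We also take $Q=Z-X$ if there are no special pairs.

Let $\Lambda^*$ be the union of $\Lambda(X)$ and all $\Lambda(\sigma)$. The
field $\cK=\cK_1(\Lambda^*)$ is Galois over $k(X)$, of degree $D_0=O_B(1)$. It
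has a primitive element $\vartheta$ whose minimal polynomial has size $O_B(1)$,
and so it is unramified at $f$. Let $\tilde C$ be the curve whose function
field is a residue field of $\cK$ above $f$, and let $D$ be its degree over
$C$. In the split case $D\le D_0/2$. The elements $\vartheta$, $\sigma$ and
$\zeta\in\Lambda^*$ give functions of degree $O_B(d)$ on $\tilde C$.

Off the zero set of one polynomial of size $O_B(1)$ in $k[X]$, all conjugates
of these elements are locally holomorphic in $(X,t)$, distinct ones take
distinct values, and every $\sigma$ and $\zeta$ has non-zero $X$-derivative. We
may also require that the leading coefficients of $F$ and $Q$ do not vanish
there. Discarding $O_B(d)$ branch points, we assume that all this holds at
$(x(p),\pi(p))$ for every ramification point $p$. In particular $p$ has $D$
preimages $\tp$ on $\tilde C$, and these are separated by $\vartheta$. Write
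$Q_p$ for the specialisation of $Q$ at $(x(p),\pi(p))$.

The preimages of the members of special pairs are partitioned into the sets
\[
 Z_\sigma=\{\tp:\sigma(\tp)=x(p')\}.
\]
In the inert case the Galois group of $\tilde C\to C$ is transitive on the
roots of each factor of $F$. So the numbers $|Z_\sigma|$ are proportional to
the weights $m_\sigma$, up to errors $O_B(d)$.

\subsection*{Step 3. Ordinary pairs}
For each member $p$ of an ordinary pair, consider the $q$ \textit{triples}
$(x(p),c,\pi(p))$ with $Q_{p'}(c)=0$. Altogether these are at most $2qN$
distinct points. Put $\cS=\cS(\eta n,\eta d)$. Remove a maximal subset imposing
independent conditions on $\cS$, and repeat this $\lceil2q/\delta\rceil$ times.
The remaining triples impose at most $\delta N$ conditions.

Let $F_0\in k[X,Z]$ be the greatest common divisor of the elements of $\cS$
vanishing at the remaining triples. Suppose that it has height $h$, and degree
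$a'$ in one of the variables. Its multiples in $\cS$ form a space of dimension
at most
\[
 (\lfloor\eta n\rfloor+1-a')(\lfloor\eta n\rfloor+1)(\eta d+1-h),
\]
and of codimension at most $\delta N$. Hence $F_0$ has size $O(\eta^{-2})$.

Choose two elements of $\cS$ which vanish at the remaining triples and have
greatest common divisor $F_0$. Fix them, at a cost of $2\delta N$ dimensions.
Their common zeros lie on $F_0=0$, on at most $d$ fibres over $T$, or on a set
of dimension at most one. We discard those fibres.

Let $P^*(X,Z)$ have size $O_B(1)$ and root set $\Lambda^*$. The resultant in
$Z$ of $F_0P^*(X,Z)$ and $Q(X',Z)$ is non-zero, and it has size at most $B'-B$
by the choice of $B'$. We discard the branch points of the ordinary pairs lying
on it. By (\ref{few}) there are at most $\delta^2N$ of them, so this step
removes only $O(\delta N)$ special pairs. Now no triple lies on $F_0$, and for
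every ordinary pair we have
\begin{equation}\label{coprime}
 Q_{p'}(\zeta(\tp))\ne0\qquad(\zeta\in\Lambda^*).
\end{equation}

If one of the triples of $p$ is among the remaining triples, then it moves on a
fixed curve. Thus $\tau=0$, or the derivative of $x(p)$ along $\cM$ is a
multiple of $\tau$. We call such a fold $p$ \textit{rigid}. Let $\cG$ be the
set of points of $\tilde C$ above those ordinary pairs which have no rigid
member.

We claim that there is an effective divisor $M$ on $\tilde C$, of degree
$O_B(J\eta N)$ and disjoint from the points above ramification points, with the
following property. For each $\tp\in\cG$ and each root $c$ of $Q_{p'}$ there is
a polynomial $G(z)$ of degree $O_B(\eta n)$ such that
\begin{equation}\label{interp}
\begin{array}{c}
 \mbox{$G^J\in L(M)[z]$, and $G$ is non-zero at $(\tp,c)$}\\
 \mbox{and zero at all other such $(\tp_1,c_1)$.}
\end{array}
\end{equation}
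To see this, let $P$ be the triple belonging to $(p,c)$. Let $\{P_i\}$ be one
of the removed subsets, and choose $\Phi_i\in\cS$ equal to $1$ at $P_i$ and to
$0$ at the other points of this subset. If $P=P_i$, take $\Phi_i$. If $P$ is
not in the subset, then either $1-\sum\Phi_i$ or some $\Phi_i$ is non-zero at
$P$. In the first case take $1-\sum\Phi_i$. In the second, multiply $\Phi_i$ by
an element of $\cS(1,2g+1)$ which vanishes at $P_i$ but not at $P$. Now form
the product over the $O_B(1)$ removed subsets, put $X=x$, and multiply by a
polynomial in $\vartheta$ vanishing exactly at the other preimages of $p$. This
gives $G$.

\subsection*{Step 4. A local computation}
Let $w$ be a polynomial with coefficients in $U$, in a variable $z$ and
possibly others. Suppose that $Q(x,z)^j$ divides $w$ over $k(x)$, where
$j\ge1$. Let $\zeta\in\Lambda(X)$, and let $\tp$ lie above a ramification point
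$p$. We claim that $(\partial_z^jw)|_{z=\zeta}$ has a pole of order at most
$e_p/2$ at $\tp$, and of order less than $e_p/2$ in each of the following
cases:
\begin{itemize}
\item[(i)] $p$ is not a fold;
\item[(ii)] $p$ is a rigid fold;
\item[(iii)] $p$ is a fold which is not free;
\item[(iv)] $\tp\in Z_\sigma$ and $\zeta\in\Lambda(\sigma)$.
\end{itemize}
Put $\nu=e_p/e'_p$. If $\nu<2$, the claim follows from Step 1, as does the
bound $e_p/2$ if $\nu=2$. So let $\nu\ge2$.

Let $y(X,t)$ be any holomorphic function near $(x(p),t_0)$ which is independent
of $f$ and has $y_X\ne0$. Write $y_0$ for its value at $p$, and $Y=y-y_0$. The
branch at $p$ has a Puiseux expansion $t=t_0+\kappa Y^\nu+\ldots$ with
$\kappa\ne0$. Differentiating it along $u\in U$ with $y$ fixed gives
\begin{equation}\label{puiseux}
 u^y:=-y_X\frac{dt}{dy}\,u=\tau-\kappa\nu\xi Y^{\nu-1}+o(Y^{\nu-1}),
 \qquad\xi=\partial y_0 .
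\end{equation}
Apply this to the coefficients of $w$, so that $\tau$ and $\xi$ become
polynomials in $z$, and take for $y$ the branch of $\zeta$ determined by $\tp$.
Since $\partial_z^{j-1}w$ vanishes at $z=y$, we get
\begin{equation}\label{key}
 \tau^{(j-1)}(y)=\kappa\nu\,\xi^{(j-1)}(y_0)Y^{\nu-1}+o(Y^{\nu-1}).
\end{equation}
The left side is a polynomial in $Y$, so $\tau^{(j)}(y)=O(Y^{\nu-2})$. By
(\ref{puiseux}) the pole in question has order at most $e'_p$, which settles
(i).

If $\nu=2$, then (\ref{key}) gives $\tau^{(j-1)}(y_0)=0$ and
$\tau^{(j)}(y_0)=2\kappa\xi^{(j-1)}(y_0)$. We must show that
$\tau^{(j)}(y_0)=0$. In case (ii) this is clear, because $\tau=0$ or $\xi$ is a
multiple of $\tau$.

In cases (iii) and (iv) there is a second fold $p'$ in the same fibre, and a
local root $y'$ of $Q$ near $p'$, such that $y'(p')=y_0$ identically on $\cM$.
In (iii) take $y'=y$. In (iv) take the root with $y'(\sigma(X,t),t)=y(X,t)$.
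The Puiseux expansions of $t$ in terms of $y$ at $p$, and in terms of $y'$ at
$p'$, are different. In (iii) this holds because $x$ generates $k(x)$. In (iv),
equality would give $F(x_1,x_2)=0$ for two distinct roots of $f$. As $A_n$ is
doubly transitive, $F(x_1,X')$ would then have $n-1$ roots, which is impossible
for large $n$.

So the difference of the two expansions begins with $\kappa'Y^{\nu'}$, where
$\kappa'\ne0$ and $\nu'\ge2$ is constant on $\cM$. Differentiating gives
\[
 w^y-w^{y'}=-\kappa'\nu'\xi(z)Y^{\nu'-1}+o(Y^{\nu'-1}).
\]
Both terms on the left are divisible by $(z-y_0-Y)^j$. Hence
$\xi^{(j-1)}(y_0)=0$, and the claim follows.

Put $c_p=\lfloor(e_p-1)/2\rfloor$ in cases (i)--(iii), and $c_p=e_p/2$
otherwise. For $\zeta\in\Lambda(X)$ define a divisor on $\tilde C$ by
\[
 E_\zeta=\sum_{\tp}c_p\,\tp-\sum_{\sigma:\,\zeta\in\Lambda(\sigma)}Z_\sigma .
\]
The number $c_p-(e_p-1)/2$ is $0$ for odd $e_p$, and $\pm1/2$ for even $e_p$.
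As the monodromy is even, each fibre has an even number of points with $e_p$
even. A free fold which was left over is therefore balanced by an unpaired
point contributing $-1/2$. A pair with a rigid member contributes at most $0$.
So the Riemann--Hurwitz formula gives
\begin{equation}\label{chi}
 \chi(E_\zeta)\le\frac12|\cG|+\frac12\sum_\sigma|Z_\sigma|
 -\sum_{\sigma:\,\zeta\in\Lambda(\sigma)}|Z_\sigma|+nD .
\end{equation}

\subsection*{Step 5. The filtration}
Put
\[
 \ell=\lfloor\rho n\rfloor,\qquad\ell'=\ell-qJ,\qquad
 r=\Bigl\lceil\frac{\ell}{qJ}\log\frac1\delta\Bigr\rceil .
\]
Call the points of $\cG$ and of the $Z_\sigma$ \textit{marked}. Let $E$ be a
divisor on $\tilde C$ with multiplicity at most $e_p/2$ at each marked point.
Let $V_i(E)$ be the space of polynomials $v\in L(E)[z_1,\ldots,z_i]$, of degree
less than $\ell'$ in each variable, which satisfy the following conditions for
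every $h\le i$. Here $s$ is a local parameter at $\tp$.
\begin{itemize}
\item[(A)] If $\tp\in\cG$ and $Q_{p'}(c)=0$, then $s^{e_p/2}v$ lies in the
ideal $(s,(z_h-c)^J)$.
\item[(B)] If $\tp\in Z_\sigma$ and
$\zeta'\in\Lambda(\sigma)\setminus\Lambda(X)$, then $s^{e_p/2}v$ lies in the
ideal $(s^2,(z_h-\zeta'(\tp))^{J-1})$.
\end{itemize}
Both conditions are preserved by multiplication with functions regular at the
marked points. Write $h_i(E)=\dim V_i(E)/\ell'^{\,i}$.

Consider the space of polynomials $w$ in $z_1,\ldots,z_r$, of degree less than
$\ell$ in each, with coefficients in $U$. Its dimension is $\ell^r\dim U$. Let
$\hat Q(z)$ be the monic multiple of $Q(x,z)$. We filter this space by
divisibility by
\[
 \Pi_{i,j}=\hat Q(z_1)^J\cdots\hat Q(z_i)^J\hat Q(z_{i+1})^j
 \qquad(0\le i<r,\;0\le j<J),
\]
and finally by $\Pi_{r,0}$. Let $w=\Pi_{i,j}v$. By Gauss's lemma, at each point
the poles of $v$ are no worse than those of $w$.

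We check that $v$ satisfies (A) and (B) for $h\le i$, using (\ref{puiseux})
with $y=X$. Let $c$ be a root of $Q_{p'}$ but not of $Q_p$; by (\ref{coprime})
and Step 2 this covers both conditions. Computing $\tau(w)$ at $p'$ shows that
it is divisible by $(z_h-c)^J$. Computing it at $p$, where $\Pi_{i,j}$ is prime
to $z_h-c$, gives (A). For a special pair, the coefficient of $Y$ at $p'$ shows
in the same way that $\xi_{p'}(w)$ is divisible by $(z_h-c)^{J-1}$. Since
$x(p')=\sigma(x(p),t_0)$ on $\cM$, we have
$\xi_{p'}=\sigma_X\xi_p+\sigma_t\tau$ with $\sigma_X\ne0$. So $\xi_p(w)$ has
the same divisibility. Thus $w^y=o(Y)$ at $p$ modulo $(z_h-c)^{J-1}$, which
gives (B).

On the graded piece with index $(i,j)$, the class of $w$ is determined by $v$
modulo $\hat Q(z_{i+1})$. The powers $1,\vartheta,\ldots,\vartheta^{D-1}$ are
independent over $k(x)$. So the map
\[
 (v_0,\ldots,v_{D-1})\mapsto
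 \Bigl(\sum_b\vartheta^bv_b\big|_{z_{i+1}=\zeta}\Bigr)_{\zeta\in\Lambda(X)}
\]
is injective on the sum of $D$ copies of this piece. Put
\[
 A=2(x)_\infty+D(\vartheta)_\infty+\ell\sum_{\zeta\in\Lambda^*}(\zeta)_\infty,
\]
a divisor of degree $O_B(\rho N)$. If $j\ge1$, then by Step 4 and Gauss's lemma
the coefficients of the $\zeta$-component with respect to $z_{i+2},\ldots,z_r$
lie in $V_i(E_\zeta+A)$.

For $j=0$ we use only that the poles are bounded by a divisor of degree
$O(ND)$. After division by $\ell^r$, these pieces contribute $O(N/J)$ in total.
Likewise the last term of the filtration contributes
$O((\ell'/\ell)^rN)=O(\delta N)$. Therefore
\begin{equation}\label{filt}
 D\dim U\le\sum_{i<r}\;\sum_{\zeta\in\Lambda(X)}
 \frac J\ell\Bigl(1-\frac{qJ}\ell\Bigr)^ih_i(E_\zeta+A)+O(\delta ND).
\end{equation}

\subsection*{Step 6. Replacing variables by random choices}
We define a random process on divisors. To \textit{kill} a point $\tp\in\cG$ is
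to set its multiplicity to $e_p/2-1$. To \textit{ring} a label
$\zeta'\in\Lambda^*\setminus\Lambda(X)$ is to add $\ell(\zeta')_\infty$, and to
set the multiplicity to $e_p/2-2$ on every $Z_\sigma$ with
$\zeta'\in\Lambda(\sigma)$. In one move at most one label rings, and each label
which has not yet rung does so with probability $(J-2)/\ell'$. If none rings,
then each point of $\cG$ is killed independently with probability $qJ/\ell'$.

Let $E'$ arise from $E$ by one move. Let $\psi_{i,\tp}(E)\in[0,1]$ be the rank
of the map $v\mapsto(s^{e_p/2}v)(\tp)$ on $V_{i-1}(E)$, divided by
$\ell'^{\,i-1}$. We claim that
\begin{equation}\label{move}
 h_i(E)\le\ex\,h_{i-1}(E')+\frac{qJ}{\ell'}\sum_{\tp\in\cG}
 \bigl(\psi_{i,\tp}(E)-\psi_{i,\tp}(E-M)\bigr).
\end{equation}
Let $v\in V_i(E)$ and write $z=z_i$. For each label $\zeta'$ which has not yet
rung, and each $b\le J-3$, condition (B) shows that
$(\partial_z^bv)|_{z=\zeta'}$ lies in $V_{i-1}$ of the divisor obtained by
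ringing $\zeta'$. This accounts for the terms of $\ex\,h_{i-1}(E')$ in which a
label rings.

Suppose now that all these derivatives vanish. Then
$v=v_1\prod(z-\zeta')^{J-2}$, where $\deg_zv_1<\ell''$ and $\ell''/\ell'$ is
the probability that no label rings. The coefficients of $v_1$ with respect to
$z$ lie in $V=V_{i-1}(E)$. By (\ref{coprime}), $v_1$ still satisfies (A) for
the variable $z$.

We bound from below the number of conditions which this imposes on the
polynomials of degree less than $\ell''$ over $V$. For given $(\tp,c)$ take $G$
from (\ref{interp}), and consider $G^J(z-c)^bV_{i-1}(E-M)$ for $b<J$. These
polynomials have degree less than $\ell''$, as $\eta$ is small. They satisfy
the conditions at all other $(\tp_1,c_1)$, while the condition at $(\tp,c)$ has
rank $J\ell'^{\,i-1}\psi_{i,\tp}(E-M)$ on their span. So the dimension of the
space of possible $v_1$, divided by $\ell'^{\,i-1}$, is at most
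\[
 \ell''h_{i-1}(E)-qJ\sum_{\tp\in\cG}\psi_{i,\tp}(E-M).
\]
On the other hand, killing a set of points lowers $h_{i-1}$ by at most the sum
of their $\psi_{i,\tp}(E)$. Given that no label rings, the expectation of
$h_{i-1}(E')$ is therefore at least
$h_{i-1}(E)-(qJ/\ell')\sum\psi_{i,\tp}(E)$. As $\ell''\le\ell'$, this proves
(\ref{move}).

Put $I=\lceil\delta^{-2}\rceil$. Iterate (\ref{move}) starting from
$E_\zeta+A+bM$, and average over $1\le b\le I$. The moves do not depend on $b$,
so the error terms telescope. For $i<r$ their total is at most
$(rqJ/\ell')|\cG|/I=O(\delta ND)$. The divisors $A$, $IM$ and
$\ell(\zeta')_\infty$ have total degree $O(\delta N)$, by the choice of $\rho$
and $\eta$. Hence
\begin{equation}\label{classical}
 h_i(E_\zeta+A)\le\ex\,h^0(E^*-Z)+O(\delta ND).
\end{equation}
Here $E^*$ is obtained from $E_\zeta$ by setting the multiplicity to $e_p/2-2$
on each $Z_\sigma$ for which a label of $\sigma$ rings within $i$ moves. Given
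the labels which ring, say $a$ in number, the set $Z$ contains each point of
$\cG$ independently with probability $\lambda=1-(1-qJ/\ell')^{i-a}$.

\subsection*{Step 7. Conclusion}
We apply Lemma \ref{noether} on $\tilde C$, with $\Delta=(x)_\infty$. Take a
non-trivial $k$-linear combination in $\cK$ of the $X^a\vartheta^b$ with
$a\le a_0$ and $b<D_0$. The numerator of its norm to $k(X)$ has degree at most
$D_0a_0+O_B(1)$, and it is divisible by $f^D$ if the combination vanishes on
$\tilde C$. So for some $a_0=nD/D_0-O_B(1)$ these functions are independent
over $k$ on $\tilde C$. They then span a subspace of codimension $O_B(1)$ in
its function field. After $O_B(1)$ further multiplications by $x$ and
$\vartheta$ they span the whole field.

Thus for some $r_0=nD/D_0+O_B(1)$ and some effective $M_0$ of degree $O_B(d)$,
the direct image of $\mathcal{O}(r_0\Delta+M_0)$ on $T$ contains a trivial
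bundle of full rank. Consequently
$h^1(r_0\Delta)\le gnD+\deg M_0=O_B(d)$. So Lemma \ref{noether} holds with
$c=O_B(d)$ and
\begin{equation}\label{W}
 W=\frac{D}{D_0}ND+O_B(d).
\end{equation}

Write $|\cG|=2\gamma W$ and $\sum|Z_\sigma|=2\mu W$. The genus of $\tilde C$ is
at most $r_0dD+O_B(d)$. By the Riemann--Hurwitz formula we may therefore assume
that $\gamma+\mu\le1$, after enlarging $r_0$ by $O_B(1)$. Define
$\omega\in[-1,1]$ by
\[
 2\mu W\omega=\sum_\sigma\varepsilon_\sigma|Z_\sigma|,
\]
with $\omega=0$ if $\mu=0$. Here $\varepsilon_\sigma=-1$ if a label of $\sigma$
has rung. Otherwise $\varepsilon_\sigma=0$ if $\zeta\in\Lambda(\sigma)$, and
$\varepsilon_\sigma=1$ if not.

Let $S\subset\cG$, with $|\cG\setminus S|=\beta|\cG|$. By (\ref{chi}),
\[
 \frac{W+\chi(E^*-S)}{2W}\le\frac{1-\gamma-\mu}{2}+\mu\omega+\gamma\beta
 +O_B(1/n).
\]
Lemma \ref{noether} and the convexity of $a\mapsto a_+^2$ give
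\[
 h^0(E^*-S)-\lambda|\cG\setminus S|\le
 W\Bigl(\frac{1-\gamma-\mu}4+\mu\omega_+^2+\gamma(\beta^2-2\lambda\beta)\Bigr)
 +O_B(d).
\]
Note that $\beta^2-2\lambda\beta\le(1-2\lambda)_+$ for $0\le\beta\le1$. The
points of $\cG$ in one fibre are separated by polynomials in $x$ and
$\vartheta$ of degree $O_B(1)$. So Lemma \ref{random} applies with an error
$O_B(d)$, and (\ref{filt}) and (\ref{classical}) yield
\begin{equation}\label{final}
 D\dim U\le W\Bigl(\frac{1-\gamma-\mu}4+\mu\,\ex\,\omega_+^2
 +\gamma\,\ex(1-2\lambda)_+\Bigr)+O(\delta ND).
\end{equation}
The expectations now include the choice of $(i,\zeta)$, with probability
$(J/\ell)(1-qJ/\ell)^i$ for all $i\ge0$.

Let each move take time $J/\ell$. As $n\to\infty$, the process converges to
independent exponential clocks on $\Lambda^*$, stopped when the first label
$\zeta$ of $X$ rings. The clocks have rate $1$ on $\Lambda(X)$ and rate $1-2/J$
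elsewhere. Changing the latter rate to $1$ alters probabilities by $O_B(1/J)$.
As $|\Lambda^*|=O_B(1)$, the convergence is uniform.

In the limit $\lambda=1-e^{-q\theta(X)}$ is uniformly distributed on $[0,1]$,
so
\[
 \ex(1-2\lambda)_+=\tfrac14+O(\delta).
\]
Also $\omega$ becomes the variable of Lemma \ref{labels}, formed with weights
proportional to the $|Z_\sigma|$.

In the inert case, the $|Z_\sigma|$ differ from a multiple of the weights
$m_\sigma$ by $O(\delta ND)$ in total. The quantity $\mu W\omega_+^2$ is
Lipschitz in the $|Z_\sigma|$, with an absolute constant. So Lemma \ref{labels}
gives $\mu W\ex\,\omega_+^2\le\mu W/4+O(\delta ND)$. By (\ref{W}) and
(\ref{final}) we obtain $\dim U\le N/4+O(\delta N)$.

In the split case $Q=Z-X$. Then $\omega_+^2$ is at most the total weight of the
$\sigma$ with $\theta(\sigma)>\theta(X)$, which has mean $1/2$. So the bracket
in (\ref{final}) is at most $1/2+O(\delta)$. But here $W\le ND/2+O_B(d)$ by
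(\ref{W}), and again $\dim U\le N/4+O(\delta N)$.

Since $\delta$ may be taken arbitrarily small, Theorem \ref{geo} follows.

\end{document}
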